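# Selmer groups of triple products of modular forms, without an Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Kolyvagin's theorem for Gross–Kudla–Schoen cycles. If the $p$-adic Abel–Jacobi class of the diagonal cycle of a general balanced triple of newforms is non-zero, then it spans the Bloch–Kato Selmer group. This holds for all levels and all primes $p$. For unbalanced ordinary triples we prove that non-vanishing of the central $L$-value forces the Selmer group to vanish. This gives the finiteness of the $p$-primary Tate–Shafarevich groups left open by the rank-zero theorem of Darmon and Rotger.

## 1. Introduction

Let $f,g,h$ be cuspidal newforms of weights $k_1,k_2,k_3$ whose characters have trivial product. **Throughout, $k_1\ge2$ and $f$ does not have complex multiplication.** Let $L/\mathbf Q_p$ be a large finite extension with ring of integers $O$. Let $V_f,V_g,V_h$ be the associated representations over $L$, on which arithmetic Frobenius at $\ell$ has trace $a_\ell$. Put
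$$s_0=\tfrac12(k_1+k_2+k_3-2),\qquad W=V_f,\qquad U=V_g\otimes V_h(1-s_0),\qquad V=W\otimes U .$$
Then $V\cong V^*(1)$, and the Bloch–Kato conjecture predicts
$$\dim H^1_f(\mathbf Q,V)=\operatorname{ord}_{s=s_0}L(f\otimes g\otimes h,s).$$

The weights are *balanced* if each is smaller than the sum of the other two. In that case the diagonal in the cube of a modular or Shimura curve gives *diagonal classes* in $H^1_f(\mathbf Q,V)$ (see §2). They are the analogues of Heegner points [GK, GS]. No Euler system extending them is known for a general triple.

### Previous results

- Alonso–Castella–Rivero [ACR] and Castella–Do [CD] bound the Selmer group when one or two of the forms have CM, using anticyclotomic Euler systems.
- Y. Liu [Li] and Liu–Tian [LT] treat twisted triple products of elliptic curves by level raising.
- H. Wang [Wa] proves the rank-one statement for the symmetric cube of a weight-two form, under large-image and ramification hypotheses modulo $p$. He notes that for the full triple product the local terms have rank three, so Howard's bipartite formalism does not apply.
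- For an elliptic curve $E$ and a tensor product $\varrho$ of two odd Artin representations, Darmon–Rotger [DR2] prove that $L(E,\varrho,1)\ne0$ kills the $\varrho$-part of the Mordell–Weil group. Their method does not bound the Selmer group or Ш. Bertolini–Seveso–Venerucci [BSV] prove the underlying reciprocity law in all unbalanced weights.
- Castella–Hsieh [CH] show, for auxiliary CM forms, that a non-zero generalised Kato class forces Selmer rank two.

### New results

We consider direct summands $V_1\subset V$ of two types.

- **(a)** Neither $g$ nor $h$ is a twist of $f$, and $V_1=W\otimes U_1$ with $U_1$ an absolutely irreducible summand of $U$.
- **(b)** $f=g=h$ and $V_1=\operatorname{Sym}^3V_f(1-s_0)$.

If the three forms are non-CM and no two are twists of each other, then $V_1=V$ is of type (a).

**Theorem A.** *Let the weights be balanced and let $p$ be any prime. Let $V_1\cong V_1^*(1)$ be of type (a) or (b). If the $V_1$-component of a diagonal class is non-zero, then it spans $H^1_f(\mathbf Q,V_1)$.*

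There is no hypothesis on the levels, the reduction at $p$, or the residual representations. The hypothesis is the non-vanishing of a class; we do not deduce it from analytic rank one. In the setting of [DR1] it follows from the non-vanishing of a $p$-adic $L$-value.

In unbalanced weights we need the hypotheses of the reciprocity law.

**(H)** We have $k_1\ge k_2+k_3$. The prime $p\ge5$ divides none of the levels, and $f,g,h$ are ordinary at $p$. The gcd of the three levels is squarefree, and the local root numbers of $V$ at finite places are $+1$. Any form of weight one has distinct Frobenius eigenvalues at $p$ and is not induced from a real quadratic field in which $p$ splits.

Let $\kappa$ be the generalised Kato class attached to ordinary $p$-stabilisations of $f,g,h$ (see §6).

**Theorem B.** *Assume (H).*

1. *Suppose that $U$ is absolutely irreducible or that $k_2=k_3=1$. If $L(f\otimes g\otimes h,s_0)\ne0$, then $H^1_f(\mathbf Q,V)=0$.*
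2. *Suppose that $U$ is absolutely irreducible. If $L(f\otimes g\otimes h,s_0)=0$ and $\kappa\neq0$, then $\dim H^1_f(\mathbf Q,V)=2$.*

**Corollary C.** *Let $E/\mathbf Q$ be a non-CM elliptic curve. Let $\varrho_1,\varrho_2$ be odd irreducible two-dimensional Artin representations, with $\det\varrho_1\det\varrho_2=1$ and conductors prime to that of $E$. Let $F$ be the field cut out by $\varrho=\varrho_1\otimes\varrho_2$. Let $p\ge5$ be a good ordinary prime for $E$. Suppose each $\varrho_i$ is unramified at $p$, has distinct Frobenius eigenvalues there, and is not induced from a real quadratic field in which $p$ splits.*

*If $L(E,\varrho,1)\neq0$, then the $\varrho$-isotypic parts of $\mathrm{Sel}_{p^\infty}(E/F)$ and of* Ш$(E/F)[p^\infty]$ *are finite.*

This is Theorem B(1) in weights $(2,1,1)$, by modularity of $E$ and of the $\varrho_i$. The root number condition is automatic because the levels have gcd $1$.

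### Method and credit

Da Ronche, Longo, Vigni and Zerman [DLVZ], following Mazur–Rubin and Howard, control Selmer groups by a special class that lives in a Hida family. They work over artinian quotients, and they reach a given point through nearby specialisations with uniformly bounded errors.

Our setting is analogous: we put $f$ and its diagonal class in a *tame* Hida family, whose variable is a character modulo an auxiliary prime $\ell\equiv1\pmod{p^n}$. We use their idea of nearby specialisations to reach unbalanced weights through nearby balanced ones. We show that a class which lifts to first order along all these families leaves no room for a second Selmer class. No Kolyvagin derivatives are needed.

The primes $\ell$ are Taylor–Wiles primes. Their use up to bounded error, without residual hypotheses, is due to Pan and to Newton–Thorne [NT]. Obstructing first-order lifts by a choice of Frobenius appears, for twists by ring class characters, in OpenAI's announced proof of the $p$-converse (see [BT, §1.2.2]). We use no result from that work.

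## 2. Diagonal classes and quoted results

Let $B/\mathbf Q$ be an indefinite quaternion algebra, possibly split, and assume that $L$ splits $B$. Let $Y/\mathbf Q$ be its Shimura curve of sufficiently small level $K=\prod K_v$. For split $B$ we take the open curve. A bar denotes base change to $\overline{\mathbf Q}$.

Choose $N$ divisible by $p$, by the discriminant of $B$ and by all levels. Fix a prime $r\equiv1\pmod N$. Let $S$ be a finite set of primes containing those dividing $Nr$, and large enough to support the fixed Hecke operators below. Write $G=G_{\mathbf Q,S}$ and $G_p=G_{\mathbf Q_p}$.

Suppose the weights are balanced. Let $\Lambda_i$ be the sheaf on $Y$ attached to a $K_p$-stable lattice in a Tate twist of $\operatorname{Sym}^{k_i-2}$. The twists are chosen so that $W$, $V_g$ and $V_h(1-s_0)$ have the Hodge–Tate weights of the cuspidal part of the respective $H^1(\bar Y,\Lambda_i)$. The invariant tensor gives a section
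$$\xi\in H^0(Y,\Lambda_1\otimes\Lambda_2\otimes\Lambda_3(-2)),\qquad \mathrm{diag}_*\xi\in H^4(Y^3,\Lambda_1\boxtimes\Lambda_2\boxtimes\Lambda_3).$$

If $B$ is split, the geometric $H^4$ vanishes because $Y$ is affine. Otherwise we kill it by a Hecke operator that acts on $(f,g,h)$ by a non-zero scalar. Hochschild–Serre and Künneth then give a class in $H^1(G,\bigotimes_iH^1(\bar Y,\Lambda_i)/\mathrm{tors})$. A *diagonal class* is its image under $q_1\otimes q_2\otimes q_3$, where the $q_i$ are any Galois-equivariant maps to $W$, $V_g$ and $V_h(1-s_0)$.

We use Poitou–Tate duality and the following results.

**(F1)** Representations attached to newforms satisfy local–global compatibility and are pure at every prime, including $p$ (Deligne, [Ca], [Sa]). Hence a triple product of weight $-1$ has $H^1(\mathbf Q_v,\cdot)=0$ for $v\ne p$, and $H^1_e=H^1_f=H^1_g$ at $p$. For $\mathfrak g=\operatorname{End}W$ one has $H^1_f=H^1$ at $v\neq p$, and $H^1_f=H^1_g$ at $p$.

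**(F2)** $H^1_f(\mathbf Q,\mathfrak g)=0$ for every $p$ [NT, Introduction, second theorem].

**(F3)** Fix a finite extension $F'/\mathbf Q_p$ and a bounded interval of Hodge–Tate weights. Let $T$ be a lattice in a representation of $G_{F'}$. If every $T/p^j$ is a subquotient of a lattice in a semistable representation with weights in that interval, then $T[1/p]$ is semistable [TL].

**(F4)** The Abel–Jacobi class of a class supported on a curve in a product of three Shimura curves, with coefficients as above, is de Rham at $p$.

Indeed, the extension in (F4) is pulled back from $H^3$ of the complement of the curve [Ja, §9]. Up to twist, this $H^3$ is a subquotient of the cohomology of a product of universal abelian schemes over that complement. Such cohomology is de Rham. See also [NN].

## 3. A criterion in Galois cohomology

Let $G_0\subset G$ be the subgroup fixing $\mu_{Np^\infty}$. Let $G_1\subset G_0$ be the subgroup acting trivially on $V_f,V_g,V_h$. An element $\gamma\in G_0$ has determinant $1$ on these three spaces. Call its traces $a_1,a_2,a_3$, and put
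$$P(\gamma)=a_1a_2a_3-a_1^2-a_2^2-a_3^2+4 .$$
Multiplying out eigenvalues gives $\det(1-\gamma\mid V)=P(\gamma)^2$. Call $\gamma$ *good* if $(a_1^2-4)P(\gamma)\neq0$.

**Lemma 3.1.** *In cases (a) and (b), good elements exist and $V_1$ is absolutely irreducible. For every summand $V'$ of $V$, restriction $H^1(G,V')\to\operatorname{Hom}(G_1,V')$ is injective.*

*Proof.* The Zariski closure of the image of $G$ in $\mathrm{GL}_2^3$ is reductive. Since $f$ is non-CM, it has a unique simple factor mapping onto $\mathrm{SL}(W)$ (Ribet). This factor lies in the closure of the image of $G_0$.

If it acted non-trivially on $V_g$, then $\operatorname{ad}^0V_g\cong\operatorname{ad}^0W$, and $g$ would be a twist of $f$. The same holds for $h$. So in case (a) the factor is $\mathrm{SL}(W)\times1\times1$, on which $P=-(a_1-2)^2$. In case (b) it is the diagonal $\mathrm{SL}(W)$, on which $P=(a_1-2)^2(a_1+1)$. The first two assertions follow.

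The $p$-adic Lie group $G/G_1$ has reductive Lie algebra. This algebra acts semisimply on $V'$, and without invariants because $V'$ has weight $-1$. By Lazard's comparison theorem and [HS, Theorem 10], $H^1(G/G_1,V')=0$. ∎

Fix stable lattices $W^\circ,U^\circ$ and a cocycle $z:G\to W^\circ\otimes U^\circ$. Let $\mathfrak g$ act on $V$ through the first factor. Give $\mathfrak a=\mathfrak g\oplus V$ the action
$$\sigma(X,y)=\bigl(\sigma X\sigma^{-1},\ \sigma y-\sigma X\sigma^{-1}z(\sigma)\bigr).\tag{1}$$
There is an exact sequence $0\to V\to\mathfrak a\to\mathfrak g\to0$, and $\mathfrak a$ contains an evident stable lattice $\mathfrak a^\circ$.

The module $\mathfrak a$ classifies first-order deformations of the pair $(W,z)$. Let $\epsilon^2=0$, and let $\sigma$ act on $W_\epsilon=W[\epsilon]$ by $(1+\epsilon c(\sigma))\sigma$. This is a representation, and $z+\epsilon y$ is a cocycle in $W_\epsilon\otimes U$, exactly when
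$$\eta(\sigma)=\bigl(c(\sigma),\ y(\sigma)-c(\sigma)z(\sigma)\bigr)\tag{2}$$
is a cocycle in $\mathfrak a$.

**Definition 3.2.** Let $\mathcal D\subset H^1(\mathbf Q_p,\mathfrak a)$ be a subspace, and let $\gamma\in G_0$. We say that $z$ *lifts at $\gamma$ within $\mathcal D$* if, for infinitely many $n$, there are a prime $\ell_n\equiv1\pmod{p^n}$ outside $S$ and a cocycle $\eta_n:G_{\mathbf Q,S\cup\{\ell_n\}}\to\mathfrak a^\circ/p^n$ such that:

1. Frobenius elements $\phi_n$ at $\ell_n$ converge to $\gamma$ in $G$;
2. $\eta_n|_{G_p}$ converges uniformly to a cocycle whose class lies in $\mathcal D$;
3. for generators $\tau_n$ of tame inertia at $\ell_n$, the values $\eta_n(\tau_n)$ converge to some $(X,y)$ with $X^2$ a non-zero scalar.

**Proposition 3.3.** *Suppose that $\mathcal D$ maps into $H^1_f(\mathbf Q_p,\mathfrak g)$, and let $\mathcal L$ be its preimage in $H^1(\mathbf Q_p,V)$. Let $\gamma$ be good, with its eigenvalues on $W$ in $L$. Suppose that $z$ lifts within $\mathcal D$ at every element of $G_1\gamma$.*

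*Let $V_1$ be of type (a) or (b), and suppose that the component $z_1\in H^1(G,V_1)$ of $z$ is non-zero. Let $b\in H^1(G,V_1^*(1))$ be non-zero and orthogonal to $\mathcal L$ at $p$. Then some isomorphism $V_1\cong V_1^*(1)$ carries $z_1$ to $b$.*

*Proof.* View $b$ as a class in $V^*(1)$, and use the exact sequence
$$0\to\mathfrak g^*(1)\to\mathfrak a^*(1)\to V^*(1)\to0 .$$

**Step 1.** *The class $b$ has a lift $\tilde b\in H^1(G,\mathfrak a^*(1))$ that is orthogonal to $\mathcal D$ at $p$ and zero at the other primes of $S$.*

Since $b_p\perp\mathcal L$, there is a functional on $H^1(\mathbf Q_p,\mathfrak a)$ that kills $\mathcal D$ and pulls back to $\langle\cdot,b_p\rangle$ on $H^1(\mathbf Q_p,V)$. By local duality it is a lift $\beta_p$ of $b_p$. For $v\ne p$ we have $b_v=0$, and we put $\beta_v=0$.

The obstruction to a global lift is therefore a locally trivial class in $H^2(G,\mathfrak g^*(1))$. The space of such classes is dual to the space of locally trivial classes in $H^1(G,\mathfrak g)$, which is zero by (F2). So a global lift exists.

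It differs from each $\beta_v$ by a class from $H^1(\mathbf Q_v,\mathfrak g^*(1))$. By (F2) and Poitou–Tate, the map
$$H^1(G,\mathfrak g^*(1))\longrightarrow\bigoplus_{v\in S}H^1_f(\mathbf Q_v,\mathfrak g)^*$$
is surjective. We may thus adjust the lift so that each difference is orthogonal to $H^1_f(\mathbf Q_v,\mathfrak g)$. By (F1) and the hypothesis on $\mathcal D$, this lift has the required properties.

After scaling $b$, we may assume that $\tilde b$ is an integral cocycle, and that it is integrally trivial at $\infty$ and at each $v\in S\setminus\{p\}$.

**Step 2.** *Reciprocity.*

Let $\gamma'\in G_1\gamma$. Take $\eta_n$ as in Definition 3.2, and let $A=\lim\eta_n(\tau_n)$. Since $\ell_n\equiv 1\pmod{p^n}$, the value $\eta_n(\tau_n)$ is fixed by $\phi_n$. So $A$ is fixed by $\gamma'$.

The local invariants of $\eta_n\cup\tilde b$ sum to zero in $O/p^n$, and only $p$ and $\ell_n$ contribute. The invariant at $p$ tends to $0$ by Step 1. As $\tilde b$ is unramified at $\ell_n$, the invariant there is a unit times $\langle\eta_n(\tau_n),\tilde b(\phi_n)\rangle$. Hence
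$$\langle A,\tilde b(\gamma')\rangle=0.\tag{3}$$

**Step 3.** *Commutators.*

On $G_1$ the cocycles $z$ and $b$ are homomorphisms. Let $G_2\subset G_1$ be their common kernel. It acts trivially on $\mathfrak a$ and $\mathfrak a^*(1)$, so $\tilde b$ is a homomorphism on $G_2$.

Since $1-\gamma$ is invertible on $V$, the map $\mathfrak a^\gamma\to\mathfrak g^\gamma$ is bijective. In an eigenbasis of $\gamma$ on $W$, let $A_1,A_2\in\mathfrak a^\gamma$ lift $1$ and $\mathrm{diag}(1,-1)$. For $\gamma'=\sigma\gamma$ with $\sigma\in G_2$, condition 3 of Definition 3.2 makes $A$ a non-zero multiple of $A_1$ or $A_2$. By (3), every $\sigma\in G_2$ satisfies
$$\langle A_i,\tilde b(\sigma)\rangle=-\langle A_i,\tilde b(\gamma)\rangle\qquad\text{for }i=1\text{ or }i=2.\tag{4}$$

One of the two homomorphisms $\langle A_i,\tilde b(\cdot)\rangle$ must vanish on $G_2$. Otherwise both are non-zero at some $\sigma$, and (4) fails for one of $1,\sigma,\sigma^2$. Fix such an $i$, and let $X\in\mathfrak g$ be the image of $A_i$.

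For $\sigma,\sigma'\in G_1$ the commutator lies in $G_2$, and the cocycle relation gives
$$\tilde b([\sigma,\sigma'])=(\sigma-1)\tilde b(\sigma')-(\sigma'-1)\tilde b(\sigma).$$
By (1), $(\sigma^{-1}-1)A_i=(0,Xz(\sigma))$. Pairing with $A_i$ therefore gives
$$\langle Xz(\sigma),b(\sigma')\rangle=\langle Xz(\sigma'),b(\sigma)\rangle\qquad(\sigma,\sigma'\in G_1).\tag{5}$$

**Step 4.** *Conclusion.*

In case (a), $X$ commutes with the projection to $V_1$, so we replace $z$ by $z_1$ in (5). In case (b), the other summands of $V$ are not isomorphic to $V_1$. Let $\Omega$ be the $L$-span of $(z,b)(G_1)$. It is $G$-stable.

Suppose that no isomorphism carries $z_1$ to $b$. By Lemma 3.1 and Schur's lemma, $\Omega\supset V_1\oplus V_1^*(1)$. Identity (5) extends bilinearly to $\Omega$. Applying it to $(v,0)$ and $(0,v')$ gives $\langle XV_1,V_1^*(1)\rangle=0$.

But $X$ is invertible, and $V_1$ contains an eigenvector of $X$. Namely, take $x\otimes u$ in case (a) and $x^{\otimes3}$ in case (b), where $x\in W$ is an eigenvector and $0\ne u\in U_1$. This is a contradiction. ∎

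## 4. Deforming the diagonal class

We treat two situations together. In both, $Y$, $\Lambda_1$ and $q_1:H^1(\bar Y,\Lambda_1)\to W^\circ$ are fixed.

- **(I)** $z$ is an integral diagonal class. Put $U_n^\circ=U^\circ$.
- **(II)** $B$ is split, and for every $n$ the class $z$ is congruent modulo $p^n$ to an integral diagonal class of a balanced triple $(f,g_n,h_n)$. That class has values in $W^\circ\otimes U_n^\circ$, where the two tensor factors of $U_n^\circ$ agree modulo $p^n$ with those of $U^\circ$. Here $\Lambda_2,\Lambda_3,\xi,q_2,q_3$ may depend on $n$.

"Integral" means that $\xi$ and the maps $q_i$ are integral. A *constant* is a non-zero element of $O$ independent of $n$.

Let $\gamma$ be good, with eigenvalues $\alpha$ and $\beta=\alpha^{-1}$ on $W$ lying in $O$. By Chebotarev, choose primes $\ell=\ell_n\equiv1\pmod{Np^{n+1}}$ with $\phi_n\to\gamma$, such that the three traces of $\phi_n$ are $a_1,a_2,a_3$ modulo $p^n$. Put $O_n=O/p^n$ and $W_n=W^\circ/p^n$.

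**Proposition 4.1.** *There are constants $\lambda,d_1,C$ such that for every $n$ there exist:*

- *a lattice $M$ in the cuspidal cohomology, with coefficients in $\Lambda_1$, of a curve whose level equals $K$ away from $\ell$;*
- *a class $\tilde z\in H^1(G_{\mathbf Q,S\cup\{\ell\}},M\otimes U_n^\circ)$ that is de Rham at $p$;*
- *an extension of $O_n$-linear Galois modules $0\to W_n\xrightarrow{\epsilon}\widetilde W\to W_n\to0$, unramified outside $S\cup\{\ell\}$;*
- *an equivariant map $\theta:M\to\widetilde W$, whose composite with $\widetilde W\to W_n$ we call $\bar\theta$.*

*They satisfy:*

1. *$C$ kills the cokernel of $\theta$;*
2. *a generator $\tau$ of tame inertia at $\ell$ acts on $\widetilde W$ as $1+\epsilon X_n$, with $C(X_n^2-d_1^2)=0$;*
3. *$\bar\theta(\tilde z)=\lambda z$ modulo $p^n$.*

The proof occupies §§4.1–4.5.

### 4.1. The tame family

Let $Y_0$ be the curve with Iwahori level at $\ell$. Write its points as $(E,C_1)$, where $C_1$ is a line in $E[\ell]$. (For non-split $B$, use the rank-two Morita summand of the $\ell$-torsion.) Let $\pi,\pi':Y_0\to Y$ send this point to $E$ and to $E/C_1$.

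The isomorphisms $E[\ell]/C_1\cong C_1$ form an $\mathbf F_\ell^\times$-torsor over $Y_0$. It corresponds to the character $\left(\begin{smallmatrix}a&*\\0&d\end{smallmatrix}\right)\mapsto a/d$ of the Iwahori subgroup. Let $\Delta$ be the quotient of $\mathbf F_\ell^\times$ of order $p^{n+1}$, and let $Y_\Delta\to Y_0$ be the resulting $\Delta$-cover.

Let $\delta\in\Delta$ be the image of $\tau$ under the mod $\ell$ cyclotomic character. It generates $\Delta$. Put $R=O[\Delta]$ and $x=\delta-1$. Let $M$ be the image of $H^1(\bar Y_\Delta,\Lambda_1)$ in its rational cuspidal part.

On a constituent of $M[1/p]$ where $\Delta$ acts by $\psi$, local–global compatibility shows that inertia at $\ell$ has semisimplification $\psi\oplus\psi^{-1}$. So $(\tau-\delta)(\tau-\delta^{-1})=0$ on $M$. Equivalently,
$$(\tau-1)^2=x^2\delta^{-1}\tau\quad\text{on }M.\tag{6}$$

The non-cuspidal cohomology of $\bar Y_\Delta$, including $H^0$ and $H^2$, comes from pairs of Hecke characters of conductor dividing $N\ell$, with components $\psi^{\pm1}$ at $\ell$. On it, $T_r$ acts by $r^a\psi(r)^{\pm1}+r^{a'}\psi(r)^{\mp1}$, where $a,a'$ are fixed and $|a-a'|=k_1-1$.

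The torsion in $H^*(\bar Y_\Delta,\Lambda_1)$ has exponent bounded independently of $\ell$. Indeed, it is controlled by the invariants of the fundamental groups on $\Lambda_1\otimes L/O$ and their coinvariants on $\Lambda_1$. By strong approximation, these groups are dense in the norm-one subgroup of $K_p$.

Let $\delta_r$ be the class of $r$ in $\Delta$. For a suitable constant $c_0$, the operator
$$e=c_0\,(T_r-r^a\delta_r-r^{a'}\delta_r^{-1})(T_r-r^a\delta_r^{-1}-r^{a'}\delta_r)$$
therefore kills $H^0$, $H^2$ and the kernel of $H^1(\bar Y_\Delta,\Lambda_1)\to M$. In particular it induces a map $e:M\to H^1(\bar Y_\Delta,\Lambda_1)$. Its value $e_f$ on $f$, obtained by setting $\delta_r=1$, is a constant by the Ramanujan bound.

Every $R$-module defines a local system on $Y_0$. For $j=1,2,3$ the ring $O_n[x]/x^j$ is a quotient of $R$. Put
$$\mathcal H_j=H^1(\bar Y_0,\Lambda_1\otimes O_n[x]/x^j).$$
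Write $m\mapsto\bar m$ for reduction to $\mathcal H_1$. Multiplication by $x^j$ on coefficients gives maps $\mu_j:\mathcal H_1\to\mathcal H_{j+1}$.

### 4.2. A projector at level $K$

The map $q_1$ factors through the $K$-invariants of one automorphic representation, and these form a simple Hecke module. By Jacobson density there are an integral Hecke operator $t$, supported at $S$, and an equivariant map $i_1:W^\circ\to H^1(\bar Y,\Lambda_1)$ such that
$$t=i_1q_1\ \text{ on }H^1,\qquad t=0\ \text{ on }H^0\text{ and }H^2,\qquad q_1i_1=d\neq0 .$$
We may scale $q_1$, since this only changes $\lambda$. After scaling these maps by the exponent of the torsion in $H^*(\bar Y,\Lambda_1)$, they are defined with coefficients in $\Lambda_1/p^n$ for all $n$, with the same relations.

By strong approximation, $\pi^*$ is bijective on $H^0$ and $\pi_*$ is bijective on $H^2$. So $t$ kills $H^0$ and $H^2$ of $\bar Y_0$ with coefficients in $\Lambda_1/p^n$. The long exact sequences now show that $t^2$ kills $\ker\mu_1$, $\ker\mu_2$ and $\operatorname{coker}(\mathcal H_2\to\mathcal H_1)$.

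We have $q_1t=dq_1$ and $ti_1=di_1$. Replace $(t,q_1,i_1,d)$ by $(d^4t,d^2q_1,d^2i_1,d^5)$. Then
$$q_1\pi_*\text{ kills }\ker\mu_1\text{ and }\ker\mu_2,\qquad \pi^*i_1(W_n)\subset\operatorname{im}(\mathcal H_2\to\mathcal H_1).\tag{7}$$

### 4.3. Stabilising at $\ell$

Since $\ell\equiv1\pmod{Np^n}$, the central Hecke operator at $\ell$ acts trivially on $\mathcal H_1$. Let $w$ be the Atkin–Lehner operator, so that $\pi'_*=\pi_*w$, and put $s=\pi^*\pi_*-1$. On $\mathcal H_1$ we have
$$s^2=w^2=1,\qquad \pi_*s=\pi_*,\qquad s\pi^*=\pi^* .$$
Put $u=sw$. These relations give
$$\pi_*(u+u^{-1})=T_\ell\pi_*,\qquad (u+u^{-1})\pi^*=\pi^*T_\ell,\qquad u-u^{-1}=\pi^*\pi_*u-u^{-1}\pi^*\pi_* .\tag{8}$$

The operators $u=sw$ and $u^{-1}=ws$ are the Iwahori double cosets of $\mathrm{diag}(\ell,1)$ and $\mathrm{diag}(1,\ell)$, in some order. The same double cosets act at level $Y_\Delta$ and commute with $\Delta$. So they act compatibly on all the $\mathcal H_j$, as does $t$.

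Define
$$q=q_1\pi_*(u-\beta)=q_1(\pi'_*-\beta\pi_*),\qquad i=(\alpha-\beta)(u-\beta)\pi^*i_1,$$
$$t^\sharp=t\,(u-\beta)(u-u^{-1})(u-\beta).$$
By Eichler–Shimura, $T_\ell$ acts through $q_1$ and $i_1$ as $\alpha+\beta$ modulo $p^n$. The first two identities of (8) therefore give $qu=\alpha q$ and $ui=\alpha i$. Using also the third identity and $t\pi^*\pi_*=\pi^*i_1q_1\pi_*$, we obtain
$$t^\sharp=iq\ \text{ on }\mathcal H_1,\qquad qi=d_1:=(\alpha-\beta)^3d.\tag{9}$$
The operator $t^\sharp$ lifts compatibly to all $\mathcal H_j$. Property (7) holds with $q$ and $i$ in place of $q_1\pi_*$ and $\pi^*i_1$.

### 4.4. The deformation and its ramification

By (7), we can pull back the exact sequence $\mathcal H_1\xrightarrow{\mu_1}\mathcal H_2\to\mathcal H_1$ along $i$ and push it out along $q$. This defines $\widetilde W$. A pair $(m,v)\in\mathcal H_2\times W_n$ with $\bar m=i(v)$ gives an element of $\widetilde W$ above $v$, and $(\mu_1y,0)=\epsilon q(y)$.

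By (9), the rule $m\mapsto(t^\sharp m,q\bar m)$ defines an equivariant map $\mathcal H_2\to\widetilde W$. Let $\theta$ be the composite
$$M\xrightarrow{e}H^1(\bar Y_\Delta,\Lambda_1)\to\mathcal H_2\to\widetilde W .$$
Then
$$\theta(xm)=\epsilon\, d_1\bar\theta(m).\tag{10}$$

*Proof of 4.1(1).* The cokernel of $H^1(\bar Y_\Delta,\Lambda_1)\to\mathcal H_1$ embeds in $H^2(\bar Y_0,\Lambda_1\otimes J)$, where $J=(p^n,x)\subset R$. This group is a quotient of $H^2(\bar Y_\Delta,\Lambda_1)^2$, so $e$ kills it. Hence
$$\bar\theta(M)\supset q(e^2\mathcal H_1)\supset e_f^2d_1W_n.\tag{11}$$
By (10), the constant $C=e_f^4d_1^3$ kills the cokernel of $\theta$.

*Proof of 4.1(2).* Inertia at $\ell$ acts trivially on $W_n$, so $\tau=1+\epsilon X_n$ on $\widetilde W$ for some $X_n$. By construction, for each $m\in\mathcal H_2$,
$$(\tau-1)t^\sharp m=\mu_1(y)\quad\text{with}\quad q(y)=X_nq(\bar m).\tag{12}$$

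Let $m\in\mathcal H_3$ come from $eM$. Let $\nu:\mathcal H_2\to\mathcal H_3$ be induced by multiplication by $x$. The element $(\tau-1)t^\sharp m$ reduces to zero in $\mathcal H_1$, so it equals $\nu(m')$ for some $m'$. By (12), $q(\bar m')=X_nq(\bar m)$. Applying (12) to $m'$, and using $\nu\mu_1=\mu_2$, we find
$$(\tau-1)^2(t^\sharp)^2m=\mu_2(y')\quad\text{with}\quad q(y')=X_n^2q(\bar m).$$

By (6), the left side also equals $\mu_2(\tau(t^\sharp)^2\bar m)$. Since $q$ kills $\ker\mu_2$, we get $X_n^2q(\bar m)=d_1^2q(\bar m)$. Now use (11).

### 4.5. The cycle

Let $Z$ classify quadruples $(E,C_1,C_2,C_3)$, where the $C_i$ are three *distinct* lines in $E[\ell]$. Projection along $C_3$ gives an isomorphism $E[\ell]/C_1\cong C_2\to C_1$, and hence a point of $Y_\Delta$. Together with $E/C_2$ and $E/C_3$, this defines a finite map
$$\jmath:Z\to Y_\Delta\times Y\times Y .$$
Isogenies of degree $\ell$ identify the coefficient sheaves, so we can form $\jmath_*\xi$.

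If $B$ is not split, apply a constant multiple of $e\otimes e_2\otimes e_3$. Here $e_2,e_3$ are fixed polynomials in $T_r$ that kill $H^0$ and $H^2$ of the other two factors and are non-zero on $g$ and $h$. By Künneth and the torsion bound in §4.1, one constant kills the geometric $H^4$ for all $n$.

Let $\tilde z$ be the resulting Abel–Jacobi class, projected to $M\otimes U_n^\circ$. It is unramified outside $S\cup\{\ell\}$ by good reduction, and de Rham at $p$ by (F4).

*Proof of 4.1(3).* Up to a constant, $\bar\theta$ is the trace to $Y_0$ followed by $q_1(\pi'_*-\beta\pi_*)$.

After applying $\pi$, the map $Z\to Y^3$ factors through forgetting $C_1$, which has degree $\ell-1$. So this term vanishes modulo $p^n$.

After applying $\pi'$, we have the sum of $(E/C_1,E/C_2,E/C_3)$ over distinct triples of lines. We compute it by inclusion–exclusion.

- The sum over all triples is $T_\ell\otimes T_\ell\otimes T_\ell$ applied to $\mathrm{diag}_*\xi$.
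- The sum over triples with $C_1=C_2$ is $1\otimes1\otimes T_\ell T_\ell^{\,t}$ applied to $\mathrm{diag}_*\xi$. To see this, take $E/C_1$ as the base point. The other two pairs are similar.
- The sum over triples with $C_1=C_2=C_3$ is $(\ell+1)\,\mathrm{diag}_*\xi$.

These formulas hold up to powers of $\ell$, which come from the action of isogenies on $\xi$ and are $1$ modulo $p^n$. On the $i$-th factor, $T_\ell$ and its transpose $T_\ell^{\,t}$ both act through $q_i$ as $a_i$ modulo $p^n$. The total multiplier is therefore
$$a_1a_2a_3-(a_1^2+a_2^2+a_3^2)+2(\ell+1)\equiv P(\gamma)\pmod{p^n}.$$
Since $P(\gamma)\neq0$, Proposition 4.1 is proved. ∎

### 4.6. Passing to the limit

Split $\widetilde W=W_n[\epsilon]$ as an $O_n$-module. Write the Galois action as $(1+\epsilon c_n(\sigma))\sigma$, and represent $\theta(\tilde z)$ by a cocycle $\lambda z+\epsilon y_n$. Then $z+\epsilon y_n$ is a cocycle for the action defined by $\lambda c_n$. By (2) we obtain a cocycle $\eta_n$ in $\mathfrak a^\circ/p^n$.

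The group $G_p$ is topologically finitely generated. So, along a subsequence, $c_n|_{G_p}$, $y_n|_{G_p}$ and $\eta_n(\tau_n)$ converge. The $\mathfrak g$-component of $\lim\eta_n(\tau_n)$ has square $\lambda^2d_1^2\neq0$. Thus conditions 1 and 3 of Definition 3.2 hold.

Let $(W_\epsilon,z_\epsilon)$ be the deformation over $G_p$ attached to $\eta=\lim\eta_n|_{G_p}$. Over $L$, the map $v+\epsilon v'\mapsto\lambda v+\epsilon v'$ identifies it with the limit of the pairs $(\widetilde W,\theta(\tilde z))$.

The level of $M$ at $p$ is fixed, so only finitely many inertial types at $p$ occur. By (F1), all the $M[1/p]$ are semistable over one finite extension of $\mathbf Q_p$, and their Hodge–Tate weights are fixed. By 4.1(1), for each $j$ and all large $n$ the module $\widetilde W/p^j$ is a subquotient of $M$. Hence (F3) gives:
$$W_\epsilon\text{ is de Rham.}\tag{13}$$

## 5. Proof of Theorem A

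Scale the diagonal class $z$ so that we are in situation (I). The extension of $O$ by $M\otimes U^\circ$ defined by $\tilde z$ is rationally de Rham. A de Rham extension of semistable representations is semistable. So these extensions are all semistable over one finite extension of $\mathbf Q_p$, with bounded weights.

Each of them maps to the extension of $O_n$ by $\widetilde W\otimes U^\circ$ defined by $\theta(\tilde z)$, with cokernel killed by $C$. By (F3), the extension $\mathcal E_\epsilon$ of $L$ by $W_\epsilon\otimes U$ defined by $z_\epsilon$ is de Rham.

Let $\mathcal E=V\oplus L$ be the de Rham extension defined by $z$. Embed $\mathfrak a$ in $\operatorname{Hom}(\mathcal E,V)$ by letting $(X,y)$ send $(v,a)$ to $Xv+ay$. The image of $\eta$ in $\operatorname{Ext}^1(\mathcal E,V)$ is the class of $\mathcal E_\epsilon$.

An injection of de Rham representations splits equivariantly after tensoring with $B_{\rm dR}$. Applied to $\mathfrak a\subset\operatorname{Hom}(\mathcal E,V)$, this shows that $\eta$ lies in $\mathcal D:=H^1_g(\mathbf Q_p,\mathfrak a)$. Applied to $V\subset\mathfrak a$, it shows that
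$$\mathcal L=H^1_g(\mathbf Q_p,V)=H^1_f(\mathbf Q_p,V).$$
Also $\mathcal D$ maps into $H^1_g(\mathbf Q_p,\mathfrak g)=H^1_f(\mathbf Q_p,\mathfrak g)$.

Choose a good $\gamma$ by Lemma 3.1, and enlarge $L$ to contain its eigenvalues. We have shown that $z$ lifts within $\mathcal D$ at every element of $G_1\gamma$. Every $b\in H^1_f(\mathbf Q,V_1^*(1))$ is orthogonal to $\mathcal L$. By Proposition 3.3 and Schur's lemma, $b$ is a multiple of $z_1$ under $V_1\cong V_1^*(1)$. Finally, $z_1\in H^1_f(\mathbf Q,V_1)$ by (F1) and (F4). ∎

## 6. Proof of Theorem B

Assume (H). Since $k_1>k_2$ and $k_1>k_3$, neither $g$ nor $h$ is a twist of $f$.

Ordinary $p$-stabilisations give $G_p$-stable lines $W^+$, $V_g^+$, $V_h^+$ with unramified quotients. Put $W^-=W/W^+$. Suppressing the Tate twist, put
$$U^2=V_g^+\otimes V_h^+,\qquad U^1=V_g^+\otimes V_h+V_g\otimes V_h^+,\qquad F^+V=W\otimes U^2+W^+\otimes U^1 .$$

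The eight characters of $V|_{G_p}$ are crystalline of weight $-1$, so none is trivial or cyclotomic. Hence $H^1(\mathbf Q_p,\cdot)$ is exact and preserves dimensions on subquotients of $V$. Both $F^+V$ and $W^+\otimes U$ are Lagrangian. As $k_1\ge k_2+k_3$, the subspace $W^+\otimes U$ carries exactly the positive Hodge–Tate weights, where the cyclotomic character $\chi$ has weight $1$. Therefore
$$H^1_f(\mathbf Q_p,V)=H^1(\mathbf Q_p,W^+\otimes U).$$
Call a global class *balanced* if its localisation lies in $H^1(\mathbf Q_p,F^+V)$.

### 6.1. The input from [BSV]

Let $Y$ be the modular curve with $\Gamma_1$-level away from $p$ and $\Gamma_0(p)$-level at $p$. Let $g$ and $h$ move in their Hida families, over small discs of weights $(k_2',k_3')$. We use the following results of [BSV], with the first weight fixed at $k_1$.

**(R1)** (§8.1.) There is a family of classes $\kappa(k_2',k_3')$, with values in a finite sum of copies of the triple product representation. It is built from the invariant function
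$$\det(v_1,v_2)^{\frac{k_1+k_2'-k_3'-2}2}\ \det(v_1,v_3)^{\frac{k_1+k_3'-k_2'-2}2}\ \det(v_2,v_3)^{\frac{k_2'+k_3'-k_1-2}2}.\tag{14}$$
Here $v_1\in p\mathbf Z_p\times\mathbf Z_p^\times$ and $v_2,v_3\in\mathbf Z_p^\times\times\mathbf Z_p$. The function is set to zero where $\det(v_2,v_3)$ is not a unit.

One applies $\mathrm{diag}_*$, Hochschild–Serre and Künneth, with coefficients in modules of homogeneous locally analytic functions. One then applies bounded Galois-equivariant maps, linear over the weight algebras, from the three groups $H^1$ to the representations of the three forms. The first of these is an eigenmap, with unit eigenvalue, for $U_p$ or its transpose. We write $U_p$ for that operator.

**(R2)** (§8.) These classes are balanced.

**(R3)** (Theorem B.) The class $\kappa=\kappa(k_2,k_3)$ is crystalline at $p$ if and only if $L(f\otimes g\otimes h,s_0)=0$. The exceptional case of that theorem does not occur, because $p$ divides none of the levels.

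Let $z\in H^1(G,V)$ be any component of $\kappa$.

**Lemma 6.1.** *After scaling, $z$ is in situation (II).*

*Proof.* Scale the maps in (R1) so that they are integral. Choose bases of the two families of Galois representations that are adapted to the ordinary filtrations and span stable lattices at $(k_2,k_3)$.

Take $(k_2',k_3')=(k_2+j_n,k_3+j_n)$, where $j_n$ is a large multiple of $2(p-1)$ that is $p$-adically close to $0$. These weights are balanced. By continuity, the lattices, their filtrations and the classes agree modulo $p^n$ with those at $(k_2,k_3)$.

The exponents in (14) are now non-negative integers, and we may assume that the last is at least $n$. So (14) is congruent modulo $p^n$ to the same expression without the truncation. That polynomial is an integral invariant tensor $\xi$.

Since $Y$ is affine, $H^1(\bar Y,\cdot)$ commutes with specialisation of the weight. The maps of (R1), composed with the inclusion of polynomials into locally analytic functions, therefore give the required integral maps $q_i$. ∎

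### 6.2. The local condition

By (R2), after scaling again, we may choose the cocycle $z$ so that $z(G_p)\subset F^+V$. Let $\mathfrak b\subset\mathfrak g$ be the stabiliser of $W^+$. Then $\mathfrak a^+=\mathfrak b\oplus F^+V$ is $G_p$-stable.

Let $\mathcal D$ consist of the classes that come from $H^1(\mathbf Q_p,\mathfrak a^+)$ and map into $H^1_f(\mathbf Q_p,\mathfrak g)$. Since $H^0(\mathbf Q_p,\mathfrak g/\mathfrak b)=0$, the map
$$H^1(\mathbf Q_p,V/F^+V)\to H^1(\mathbf Q_p,\mathfrak a/\mathfrak a^+)$$
is injective. Hence $\mathcal L\subset H^1(\mathbf Q_p,F^+V)$, and every balanced class is orthogonal to $\mathcal L$.

**Lemma 6.2.** *The class $z$ lifts within $\mathcal D$ at every good element whose eigenvalues on $W$ lie in $L$.*

*Proof.* Apply Proposition 4.1. Replace $M$ and $\tilde z$ by their ordinary parts for $U_p$. The ordinary projector does not change $\bar\theta$ and commutes with $x$. So, by (10) and (11), the conclusions of Proposition 4.1 still hold.

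Now $M$ has its saturated ordinary submodule $M^+$. The group $G_p$ acts on $M^+$ and on $M/M^+$ through characters with values in the Hecke algebra. Inertia acts on them by $\chi^{k_1-1}$ and by $1$. Define $F^+\subset M\otimes U_n^\circ$ by the same formula as for $V$, and let $Q_n$ be the quotient.

The weights of $(f,g_n,h_n)$ are balanced, so $Q_n[1/p]$ has non-positive Hodge–Tate weights. Its $H^1_e$ is therefore zero. By (F1), the de Rham class $\tilde z$ lies rationally in $H^1_e$. So its image in $H^1(\mathbf Q_p,Q_n)$ is torsion, and it comes from $H^0(\mathbf Q_p,Q_n\otimes L/O)$.

We remove this torsion uniformly in $n$. Fix $\varphi\in G_p$ with $\det(\varphi-1\mid V/F^+V)\neq0$. This is possible because the four characters involved have infinite order. On the four graded pieces of $Q_n$, the element $\varphi$ acts by Hecke operators $\omega_1,\dots,\omega_4$. The product $\prod(\omega_j-1)$ kills $H^0(\mathbf Q_p,Q_n\otimes L/O)$.

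Replace $\tilde z$ by $\prod(\omega_j-1)\tilde z$. This multiplies $\lambda$ by the constant $\det(\varphi-1\mid V/F^+V)$. The class $\tilde z|_{G_p}$ is now represented by a cocycle with values in $F^+$.

Pass to the limit as in §4.6. Fix $\iota$ in the inertia group at $p$ with $\chi(\iota)=1+p$. For all $\sigma\in G_p$, the identity
$$(\iota-\chi(\iota)^{k_1-1})\,\sigma\,(\iota-1)=0$$
holds on $M$. By 4.1(1) it holds on $W_\epsilon$. So the $\chi(\iota)^{k_1-1}$-eigenspace $W_\epsilon^+$ of $\iota$ is $G_p$-stable and free of rank one over $L[\epsilon]$, and it lifts $W^+$.

The elements of $\theta(M^+)$ satisfy the same eigenvalue equation. After passing to a further subsequence along which the coboundaries converge, we find that $z_\epsilon$ is cohomologous to a cocycle with values in $W_\epsilon\otimes U^2+W_\epsilon^+\otimes U^1$.

Conjugate by an element of $1+\epsilon\mathfrak g$ so that $W_\epsilon^+=W^+[\epsilon]$. Since $z(G_p)\subset F^+V$ and $H^0(\mathbf Q_p,V/F^+V)=0$, the coboundary just used can be taken to come from $\epsilon V$. Both operations change $\eta$ by a coboundary. So the class of $\eta$ comes from $\mathfrak a^+$. By (13) and (F1), it lies in $\mathcal D$. ∎

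Proposition 3.3 therefore applies to $z$ and to any balanced class $b$.

### 6.3. Rank zero

Suppose that the central value is non-zero. By (R3), we can choose a component $z$ that is not crystalline. It has non-zero image in the line $H^1(\mathbf Q_p,W^-\otimes U^2)$.

Let $b\in H^1_f(\mathbf Q,V)$. Global reciprocity gives $\langle z_p,b_p\rangle=0$. This pairing factors through the perfect pairing between the lines $H^1(\mathbf Q_p,W^-\otimes U^2)$ and $H^1(\mathbf Q_p,W^+\otimes U/U^1)$. So $b_p\in H^1(\mathbf Q_p,W^+\otimes U^1)$, and $b$ is balanced.

Decompose $U$ into absolutely irreducible summands. Let $U_1$ be one to which $U^2$ projects non-trivially, and put $V_1=W\otimes U_1$. Then $z_1$ has non-zero image in $H^1(\mathbf Q_p,W^-\otimes U_1)$, so it is not crystalline. No isomorphism can carry it to a crystalline class. Proposition 3.3 therefore gives
$$H^1_f(\mathbf Q,V_1^*(1))=0 .$$

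If $U$ is irreducible, this proves (1). If $k_2=k_3=1$, the four choices of $p$-stabilisations of $g$ and $h$ give four lines $U^2$, and these span $U$. So the argument applies to every summand $U_1$. Since $V\cong V^*(1)$, part (1) follows.

### 6.4. Rank two

Let $U$ be irreducible, let the central value vanish, and let $z\ne0$ be a component of $\kappa$. By Proposition 3.3, $z$ spans the space of balanced classes. By (R3), $z$ is crystalline.

Put $F^\cap=F^+V\cap(W^+\otimes U)$ and $F^\cup=F^+V+W^+\otimes U$. Let $\mathrm{Sel}^\cap\subset\mathrm{Sel}^\cup$ be the corresponding Selmer groups. Then $\mathrm{Sel}^\cap=Lz$.

The plane $H^1(\mathbf Q_p,F^\cup/F^\cap)$ carries a non-degenerate symmetric pairing. Its two isotropic lines are the balanced line and the crystalline line. By Poitou–Tate, $\mathrm{Sel}^\cup/\mathrm{Sel}^\cap$ is its own orthogonal complement in this plane, so it is one of these two lines.

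It is not the balanced line, because every balanced class lies in $Lz$. So it is the crystalline line. Thus $H^1_f(\mathbf Q,V)=\mathrm{Sel}^\cup$, and this space has dimension two. ∎

## References

- [ACR] R. Alonso, F. Castella, Ó. Rivero, *The diagonal cycle Euler system for $\mathrm{GL}_2\times\mathrm{GL}_2$*, arXiv:2106.05322.
- [BSV] M. Bertolini, M. A. Seveso, R. Venerucci, *Reciprocity laws for balanced diagonal classes*, Astérisque 434 (2022).
- [BT] A. Burungale, Y. Tian, *Notes on the $p$-converse to the Gross–Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI*, arXiv:2612.09147.
- [Ca] H. Carayol, *Sur les représentations $\ell$-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. ENS 19 (1986).
- [CD] F. Castella, K. T. Do, *Diagonal cycles and anticyclotomic Iwasawa theory of modular forms*, arXiv:2303.06751.
- [CH] F. Castella, M.-L. Hsieh, *On the non-vanishing of generalized Kato classes for elliptic curves of rank 2*, arXiv:1809.09066.
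- [DLVZ] E. Da Ronche, M. Longo, S. Vigni, F. Zerman, *Variation of Shafarevich–Tate groups in Hida families*, arXiv:2610.22226.
- [DR1] H. Darmon, V. Rotger, *Diagonal cycles and Euler systems I*, Ann. Sci. ENS 47 (2014).
- [DR2] H. Darmon, V. Rotger, *Diagonal cycles and Euler systems II*, J. Amer. Math. Soc. 30 (2017).
- [GK] B. Gross, S. Kudla, *Heights and the central critical values of triple product $L$-functions*, Compositio Math. 81 (1992).
- [GS] B. Gross, C. Schoen, *The modified diagonal cycle on the triple product of a pointed curve*, Ann. Inst. Fourier 45 (1995).
- [HS] G. Hochschild, J.-P. Serre, *Cohomology of Lie algebras*, Ann. of Math. 57 (1953).
- [Ja] U. Jannsen, *Mixed motives and algebraic K-theory*, Lecture Notes in Math. 1400 (1990).
- [Li] Y. Liu, *Hirzebruch–Zagier cycles and twisted triple product Selmer groups*, Invent. Math. 205 (2016).
- [LT] Y. Liu, Y. Tian, *Supersingular locus of Hilbert modular varieties, arithmetic level raising and Selmer groups*, arXiv:1710.11492.
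- [NN] J. Nekovář, W. Nizioł, *Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields*, Algebra Number Theory 10 (2016).
- [NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).
- [Sa] T. Saito, *Modular forms and $p$-adic Hodge theory*, Invent. Math. 129 (1997).
- [TL] T. Liu, *Torsion $p$-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. ENS 40 (2007).
- [Wa] H. Wang, *Arithmetic level raising on triple product of Shimura curves and Gross–Kudla–Schoen diagonal cycles II: Bipartite Euler system*, arXiv:2004.14916.
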